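# Termination of flips in codimension two, with applications in dimensions four, five and six

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every minimal model program for a projective klt pair, of any dimension and with real coefficients, is eventually an isomorphism in codimension two. For log canonical pairs of any dimension, every program eventually avoids the log canonical centres of dimension at most four. We deduce termination for all log canonical fourfolds. Using the existence of minimal models, we also deduce termination for pseudo-effective fivefolds and for sixfolds whose log canonical divisor is movable.

## 1. Introduction

We work over $\mathbb C$. The theorems extend to any algebraically closed field of characteristic zero, because a counterexample would be defined over a countable subfield.

Let $(X,B)$ be a projective pair with real coefficients, and put $D=K_X+B$. A *step* is a diagram $X\xrightarrow{f}V\xleftarrow{f^+}X^+$ of birational morphisms of normal projective varieties such that:

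- $f$ is not an isomorphism, and $-D$ is $f$-ample;
- $f^+$ is small, and the birational transform of $D$ is $\mathbb R$-Cartier and $f^+$-ample.

An *MMP* is any sequence of steps. This includes flips and divisorial contractions. We assume neither $\mathbb Q$-factoriality nor any rule for choosing the steps.

### Previous results

Moraga [Mor] and Chen–Tsakanikas [CT] proved termination for pseudo-effective lc fourfolds. The best results since then are the following.

- OpenAI [O1] proved termination for all projective lc fourfolds with *rational* boundary. The preprint [O2] treats generalized Kähler fourfolds with rational data.
- Hashizume [Ha26] proved termination in every dimension for *klt* pairs with $B$ or $K_X+B$ *big*. This extends work of Han–Liu–Zhuang [HLZ] in dimension at most five.
- Birkar [Bi07] reduced termination for effective pairs of dimension $n$ to termination in dimension $n-1$; see also [HM], [CT].

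Landi's preprint [La] on semicontinuity reduces the general problem to the ACC conjecture for minimal log discrepancies. We do not use it.

### New results

A pseudo-effective $\mathbb R$-Cartier divisor $D$ is *movable* if Nakayama's asymptotic multiplicity $\sigma_E(D)$ vanishes for every prime divisor $E$ on $X$. This holds if the diminished base locus $\mathbf B_-(D)$ has codimension at least two.

**Theorem A.** *Let $(X,B)$ be a projective lc pair of dimension $n$ with real coefficients. Every MMP for $(X,B)$ terminates in each of the following cases.*

1. *$n\le4$.*
2. *$n=5$ and $K_X+B$ is pseudo-effective.*
3. *$n=6$ and $K_X+B$ is movable.*
4. *$X$ is smooth, $B=0$ and $\dim\mathbf B_-(K_X)\le4$.*

Theorem A follows from three results that hold in every dimension, with no positivity assumption. Generalized pairs and the NQC condition are recalled in §2. Ordinary pairs are the case $\mathbf M=0$.

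**Theorem B.** *In any MMP for a projective NQC klt generalized pair, all but finitely many steps are small, with flipping and flipped loci of codimension at least three.*

**Theorem C.** *Let $(X_i,B_i+\mathbf M)$, $i\ge0$, be projective klt generalized pairs with the same function field and the same nef part. Suppose their log discrepancies satisfy $a_i(E)\le a_{i+1}(E)$ for all $i$ and all divisors $E$. Then, for every real $\alpha\le2$, the sets $\{E: a_i(E)<\alpha\}$ are eventually constant.*

**Theorem D.** *In any MMP for a projective NQC lc generalized pair, all but finitely many steps are isomorphisms near every lc centre of dimension at most four.*

Theorem A(1) contains the main theorem of [Mor]. For rational $B$, A(1) is the theorem of [O1], and A(2) can be assembled from [O1], [O3] and [Bi07]. We claim no novelty for those two special cases. To our knowledge, the following are new:

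- Theorems B, C and D;
- A(1) and A(2) with real coefficients;
- A(3);
- A(4), whose new cases are $n=6,7,8$.

In A(3) the reduction drops two dimensions rather than one. We do not prove termination for all fivefolds, or for all pseudo-effective sixfolds.

Parts A(2)–(4) use the existence of minimal models, statement (MM) below, which rests on the preprint [O3]. No other argument depends on a result from 2026. In particular, A(2)–(4) hold independently of [O3] for every pair that has a minimal model.

### Sources of the ideas

Counting small discrepancies is due to Shokurov [Sh]. The treatment of the infinite families of valuations along a boundary is due to Alexeev–Hacon–Kawamata [AHK].

Two ideas in §§3–4 come from the fourfold argument of [O1]. One is the use of ceiling weights. The other is to pay for the branches of the boundary by means of intersection cohomology and small modifications. We carry these out in every dimension. We also compare two models directly over a common open set, one threshold at a time. This removes the need for rational coefficients, and for flips joining the models.

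Section 6 uses Kawamata's idea of subadjunction. Section 7 uses Birkar's threshold argument in the generalized form of [Mor] and [HM].

## 2. Preliminaries

Varieties are normal, and projective unless stated otherwise. Canonical divisors on birational models are chosen compatibly. Cohomology has rational coefficients.

### Generalized pairs

A *sub-pair* $(X,B+\mathbf M)$ consists of an $\mathbb R$-divisor $B$ and a b-divisor $\mathbf M$ defined by a nef $\mathbb R$-Cartier divisor on some model, such that $D=K_X+B+\mathbf M_X$ is $\mathbb R$-Cartier. It is a *pair* if $B\ge0$. We drop the word "generalized".

The nef part is *NQC* if $\mathbf M=\sum\mu_l\mathbf M_l$, where $\mu_l>0$ and each $\mathbf M_l$ is defined by a nef Cartier divisor. This property is preserved by $\mathbb R$-linear equivalence.

We write $\overline D$ for the b-divisor of pullbacks of $D$, and $a(E)$ for the log discrepancy of a prime divisor $E$ over $X$. A klt pair is *terminal* if $a(E)>1$ for all exceptional $E$. For a pair on a $\mathbb Q$-factorial variety, the negativity lemma gives
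$$a(E;X,B+\mathbf M)\le a(E;X,B)\le a(E;X).$$

Let $W$ be a smooth model on which $\mathbf M$ descends. Let $T=\sum T_k$ be an snc divisor containing the support of the crepant boundary. Then
$$a(E)=\sum_k \operatorname{ord}_E(T_k)\,a(T_k)+e(E),\tag{2.1}$$
where $e(E)=a(E;W,T)$ is a nonnegative integer. It is at least the codimension of the centre of $E$ on $W$ minus the number of $T_k$ containing that centre. If $e(E)=0$, then $E$ is a monomial valuation at a stratum of $T$, determined by the stratum and the integers $\operatorname{ord}_E(T_k)$.

In particular, a klt pair has $\inf_E a(E)>0$ and only finitely many exceptional divisors with $a(E)\le1$.

### Results we cite

Besides standard material from [KM], [BCHM] and [BBD], we use the following. The first three hold for quasi-projective varieties.

**(Ext)** [BZ, Lemma 4.5]. Given an lc pair and finitely many exceptional divisors with $a\le1$, there is a projective birational crepant $\mathbb Q$-factorial model, with effective boundary, on which they appear. In the klt case no other divisor is extracted.

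**(Adj)** [BZ, 4.7–4.9]. Divisorial adjunction for an NQC lc pair gives an NQC lc pair on the normalization of a component of $\lfloor B\rfloor$. Fix the dimension and a DCC set containing the $\mu_l$ and the coefficients of $B$. Then the new coefficients lie in a fixed DCC set.

**(ACC)** [BZ, Theorem 1.5]. Consider lc thresholds of $\mathbb R$-Cartier divisors $F+\mathbf P_X$ with respect to NQC lc pairs, where $F\ge0$ and $\mathbf P$ is NQC. If the dimension is fixed and all coefficients lie in a fixed DCC set, these thresholds satisfy the ACC.

**(CBF)** [CHLX, Theorem 2.3.2]; for rational coefficients see [FS, Theorem 2.20]. Let $g:T\to Z$ be a contraction. Let $(T,B_T+\mathbf M)$ be an NQC sub-pair that is effective and lc over the generic point of $Z$, with $K_T+B_T+\mathbf M_T\sim_{\mathbb R}g^*D'$. For a prime divisor $P$ over $Z$, let $t(P)$ be the lc threshold of the pullback of $P$ over its generic point, computed on crepant models. Then the b-divisor
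$$\overline{D'}-\mathbf K-\sum_P(1-t(P))P$$
is NQC.

**(MM)** If $(X,B)$ is an ordinary projective lc pair with $D=K_X+B$ pseudo-effective, it has a log minimal model. This follows from nonvanishing for smooth projective varieties [O3] and [Ha18, Theorem 1.4].

### Chains

A *chain* is an infinite sequence of sub-pairs $(X_i,B_i+\mathbf M)$ with birational morphisms $X_i\to V_i\leftarrow X_{i+1}$, such that $-D_i$ and $D_{i+1}$ are ample over $V_i$ and
$$G_i:=\overline{D_i}-\overline{D_{i+1}}\ge0.$$
We allow $G_i=0$. An infinite MMP is a chain with every $G_i\neq0$, by the negativity lemma.

View $G_i$ as a divisor on a common resolution. Let $\Sigma_i\subset V_i$ be the image of its support. Let $L_i\subset X_i$ and $L_i^+\subset X_{i+1}$ be the preimages of $\Sigma_i$.

**Lemma 2.1.** *Let $n=\dim X_i$.*

1. *The support of $G_i$ is the full preimage of $\Sigma_i$.*
2. *We have $a_i(E)\le a_{i+1}(E)$. The inequality is strict exactly when the centre of $E$ lies in $L_i$, or equivalently in $L_i^+$.*
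3. *$X_i\setminus L_i\cong V_i\setminus\Sigma_i\cong X_{i+1}\setminus L_i^+$.*
4. *If $G_i\ne0$, then $\dim L_i+\dim L_i^+\ge n-1$.*

*Proof.* The divisor $G_i$ is effective and anti-nef over $V_i$, so (1) is [KM, Lemma 3.39]. Its coefficient at $E$ is $a_{i+1}(E)-a_i(E)$, which gives (2).

A curve on the common resolution that dominates a curve contracted by either morphism has negative degree on $G_i$. So both morphisms are finite over $V_i\setminus\Sigma_i$, which gives (3).

Finally, $G_i$ descends to the normalized graph. There its support has dimension $n-1$ and maps finitely to $L_i\times L_i^+$. ∎

We call a sequence of proper closed subsets $R_i\subset X_i$ *untouched* if $R_i\cap L_i=\emptyset$ and $R_{i+1}$ is the image of $R_i$ for every $i$.

Let $r_k(X)$ be the dimension of the span of the classes of $k$-dimensional subvarieties in $H^{BM}_{2k}(X)$. The next lemma goes back to [KMM].

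**Lemma 2.2.** *Let $X$ and $X'$ be projective, with a common dense open set $U$. If $\dim(X'\setminus U)<k$, then $r_k(X')\le r_k(X)$. The inequality is strict if $\dim(X\setminus U)\ge k$.*

*Proof.* Restriction to $U$ is surjective on spans of cycle classes. For $X'$ it is also injective, by the localization sequence. A $k$-dimensional subvariety of $X\setminus U$ has nonzero class on $X$ and restricts to zero on $U$. ∎

## 3. A topological estimate

In this section $Y$ is a projective terminal variety, so $\operatorname{Sing}Y$ has codimension at least three. Let $j:Y^{\rm reg}\to Y$ be the inclusion. Let $\pi:\widetilde Y\to Y$ be a projective resolution that is an isomorphism over $Y^{\rm reg}$.

Normalize the intersection complex $IC$ so that it equals $\mathbb Q$ in degree $0$ on $Y^{\rm reg}$. By the decomposition theorem, it is a direct summand of $R\pi_*\mathbb Q$.

Using a Whitney stratification, choose an open set $Y^\flat\subset Y$ with complement of codimension at least four and with the following property. Its singular locus is a disjoint union of smooth strata $Z^\circ$, one for each codimension-three component $Z$ of $\operatorname{Sing}Y$. Then
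$$IC|_{Y^\flat}=\tau_{\le2}Rj_*\mathbb Q.\tag{3.1}$$

**Lemma 3.1.** *The dimension of $H^0(Z^\circ,R^3j_*\mathbb Q)$ is at most the number of divisors $E$ with centre $Z$ and $a(E;Y)=2$.*

*Proof.* Put $\mathbb L=R^2j_*\mathbb Q|_{Z^\circ}$. The link of $Z^\circ$ is a closed oriented $5$-manifold. By Poincaré duality, $R^3j_*\mathbb Q|_{Z^\circ}$ is the local system dual to $\mathbb L$.

Let $Y'\to Y$ be étale and let $A$ be a Weil divisor on $Y'$. The Chern class of $A$ on the smooth locus gives a section $c(A)$ of $\mathbb L$ over the preimage of $Z^\circ$. This section vanishes wherever $A$ is $\mathbb Q$-Cartier.

*Step 1: étale locally, such sections generate $\mathbb L$.* Fix a closed point $z\in Z^\circ$. By (3.1) and the decomposition theorem, the map $(R^2\pi_*\mathbb Q)_z\to\mathbb L_z$ is surjective.

Since $R^2\pi_*\mathcal O=0$, the exponential sequence shows that every class in $H^2(\pi^{-1}(z),\mathbb Z)$ comes from a line bundle on an analytic neighbourhood of the fibre. By approximation [Ar, Theorem 3.5], the restriction of this bundle to the fibre extends algebraically over an étale neighbourhood of $z$.

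We obtain an étale map $Y'\to Y$, and a component $Z'$ of the preimage of $Z^\circ$, on which $\mathbb L$ is generated by sections $c(A)$. So $\mathbb L|_{Z'}$ is trivial, and $\mathbb L$ has finite monodromy. Hence
$$d:=\dim H^0(Z^\circ,\mathbb L)=\dim H^0(Z^\circ,R^3j_*\mathbb Q).$$

*Step 2: descent.* Let $\eta$ be the generic point of $Z$. After base change to the henselization of $\mathcal O_{Y,\eta}$, the component of $Y'$ through the generic point of $Z'$ becomes finite étale. This already happens over some affine étale neighbourhood $(Y'',\eta'')\to(Y,\eta)$ with trivial residue field extension.

Take $\xi\in H^0(Z^\circ,\mathbb L)$. Its pullback to $Z'$ is $c(A')$ for some $\mathbb Q$-divisor $A'$. Pushing $A'$ forward along the finite cover gives a divisor on $Y''$ whose class is a positive multiple of $\xi$.

So $Y''$ carries divisors $A_1,\dots,A_d$ such that no nontrivial rational combination of them is $\mathbb Q$-Cartier at $\eta''$.

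*Step 3: valuations.* Let $g:\widehat Y\to Y''$ be a small $\mathbb Q$-factorialization. Its fibre over $\eta''$ has dimension at most one.

Suppose that the transform of a rational combination $A$ of the $A_k$ has degree zero on every curve of this fibre. Then it is numerically trivial over a neighbourhood of $\eta''$. By the base point free theorem, $A$ is $\mathbb Q$-Cartier at $\eta''$, so the combination is trivial. The fibre therefore contains at least $d$ irreducible curves.

Their generic points have codimension two in $\widehat Y$. They are regular points, because $\widehat Y$ is terminal. Blowing them up gives $d$ distinct divisors over $Y''$, with centre $\eta''$ and log discrepancy $2$.

For any model $W\to Y$, the map $W\times_YY''\to W$ is étale and identifies the fibres over $\eta''$ and $\eta$. Hence these $d$ valuations restrict to distinct divisors over $Y$, with centre $Z$ and log discrepancy $2$. ∎

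For a smooth, possibly disconnected, quasi-projective $T$, put
$$u(T)=\dim\operatorname{gr}^W_2H^1(T).$$

**Lemma 3.2.** *Let $T$ be a smooth dense open subset of a normal projective variety $\overline T$. Let $m$ be the number of prime divisors in $\overline T\setminus T$. Then*
$$m-b_2(\overline T^{\rm reg})\le u(T)\le m.$$

*Proof.* There is an exact sequence
$$0\to H^1(\overline T^{\rm reg})\to H^1(T)\to\mathbb Q(-1)^m\to H^2(\overline T^{\rm reg}).$$
The space $\operatorname{gr}^W_2H^1(\overline T^{\rm reg})$ consists of the relations among the classes of the exceptional divisors of a resolution. It vanishes by the negativity lemma. ∎

**Proposition 3.3.** *Let $S$ be a reduced divisor on $Y$. Let $Y^\circ\subset Y^{\rm reg}$ be an open set, with complement of codimension at least two, such that $S^\circ=S\cap Y^\circ$ is smooth. Let $\gamma$ be the number of codimension-two subvarieties of $Y$ contained in $S\setminus Y^\circ$. Let $\tau$ be the number of divisors $E$ with $a(E;Y)=2$ whose centre is a codimension-three component of $\operatorname{Sing}Y$ contained in $S$. Then*
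$$u(S^\circ)\le\gamma+\tau+b_2(Y^\circ\setminus S).$$

*Proof.* Consider the mixed Hodge structures
$$\mathcal K^\circ=\ker\big(H^3(Y^\circ)\to H^3(Y^\circ\setminus S)\big),\qquad \mathcal K=\ker\big(H^3(Y^{\rm reg})\to H^3(Y^{\rm reg}\setminus S)\big).$$
The Gysin sequence gives an exact sequence
$$H^2(Y^\circ\setminus S)\to H^1(S^\circ)(-1)\to\mathcal K^\circ\to0.$$
We also have the residue sequence
$$0\to H^3(Y^{\rm reg})\to H^3(Y^\circ)\to\bigoplus_C\mathbb Q(-2),$$
where $C$ runs over the codimension-two components of $Y\setminus Y^\circ$. Comparing it with the same sequence for $Y^{\rm reg}\setminus S$ gives an exact sequence $0\to\mathcal K\to\mathcal K^\circ\to\mathbb Q(-2)^\gamma$. So it suffices to prove that $\dim\operatorname{gr}^W_4\mathcal K\le\tau$.

By (3.1), the sequence
$$H^3(Y^\flat,IC)\to H^3(Y^{\rm reg})\xrightarrow{\ \partial\ }\bigoplus_ZH^0(Z^\circ,R^3j_*\mathbb Q)$$
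is exact.

Let $\iota$ be the inclusion of $Y\setminus Y^\flat$. This set has codimension at least four, so the cosupport condition puts $\iota^!IC$ in degrees at least $5$. Hence $H^3(Y,IC)\to H^3(Y^\flat,IC)$ is surjective. It follows that $\ker\partial$ lies in the image of $H^3(\widetilde Y)$, and so has weight $3$.

A class in $\mathcal K$ vanishes off $S$. Its image under $\partial$ therefore has zero component at every $Z\not\subset S$. By Lemma 3.1,
$$\dim\operatorname{gr}^W_4\mathcal K\le\dim\partial(\mathcal K)\le\sum_{Z\subset S}\dim H^0(Z^\circ,R^3j_*\mathbb Q)\le\tau.\qquad∎$$

## 4. Proof of Theorem C

For $\alpha\le1$ the sets in question are finite and decreasing. So assume that $\lambda:=2-\alpha$ lies in $[0,1)$. Define $\omega(x)=0$ for $x\le0$, and for $x>0$ put
$$\omega(x)=\begin{cases}\lceil x/\lambda\rceil&\text{if }\lambda>0,\\ 1&\text{if }\lambda=0.\end{cases}$$
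This function is nondecreasing and integer valued. It satisfies
$$\omega(x_1+\dots+x_r)\ge\omega(x_1)+\dots+\omega(x_r)-(r-1)\qquad(x_1,\dots,x_r>0).\tag{4.1}$$

Give each divisor $E$ the *weight* $w(E)=\omega(2-a(E))$. The functions $w_i$ are nonincreasing in $i$. If $a_i(E)<\alpha\le a_{i+1}(E)$, then $w_{i+1}(E)<w_i(E)$. So it suffices to show that the functions $w_i$ are eventually equal.

### Valuations on a terminal model

Let $(Y,\Theta+\mathbf M)$ be a $\mathbb Q$-factorial terminal pair. Write $\Theta=\sum b_jS_j$ with $0<b_j<1$, and put $S=\sum S_j$. Define
$$q_{j,k}=\omega\big(1-k(1-b_j)\big)\quad(k\ge1),\qquad q_j=\sum_{k\ge1}q_{j,k}.$$
The sum is finite, and $q_j\ge\omega(b_j)\ge1$.

Call an open set $Y^\circ\subset Y$ *neat* if its complement has codimension at least two, $Y^\circ$ and $S\cap Y^\circ$ are smooth, and $\mathbf M$ descends over $Y^\circ$.

**Lemma 4.1** (cf. [AHK, Lemma 1.5]). *Let $Y^\circ$ be neat.*

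1. *Only finitely many divisors with $a(E)<2$ have centre in $Y\setminus Y^\circ$.*
2. *Let $C\subset S_j$ be a subvariety of codimension two in $Y$ that meets $Y^\circ$. Choose regular parameters $x,y$ at its generic point with $S_j=(x=0)$. Let $E_{C,k}$ be the monomial valuation with weights $(k,1)$. Then $w(E_{C,k})=q_{j,k}$. Every exceptional divisor of nonzero weight whose centre meets $Y^\circ$ is one of the $E_{C,k}$.*

*Proof.* (1) Take a log resolution on which the preimage of $Y\setminus Y^\circ$ is part of the snc divisor $T$. Each component of this preimage has $a>1$. So in (2.1), $a(E)<2$ forces $e(E)=0$ and bounds all the orders $\operatorname{ord}_E(T_k)$.

(2) Apply (2.1) on $Y^\circ$. An exceptional divisor with $a(E)<2$ must have a centre $C$ of codimension two inside some $S_j$. Using $T=(xy=0)$ near the generic point of $C$, we get
$$a(E)=(1-b_j)\operatorname{ord}_E(x)+\operatorname{ord}_E(y)+e(E).$$
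Thus $a(E)<2$ forces $\operatorname{ord}_E(y)=1$ and $e(E)=0$. The same formula gives $a(E_{C,k})=1+k(1-b_j)$. ∎

Now let $C\subset S$ be any subvariety of codimension two in $Y$. A *branch* along $C$ is a prime divisor on the normalization $\bigsqcup S_j^\nu$ that maps onto $C$.

**Lemma 4.2.** *Suppose there are $r$ branches along $C$, lying on $S^\nu_{j_1},\dots,S^\nu_{j_r}$, where indices may repeat. Then the total weight of the divisors with centre $C$ is at least*
$$1+\sum_{s=1}^r(q_{j_s}-1).$$

*Proof.* The variety $Y$ is terminal, so it is smooth at the generic point of $C$. The blow-up $E_1$ of $C$ satisfies
$$1>2-a(E_1)\ge\operatorname{mult}_C\Theta\ge\sum_sb_{j_s}.$$
By (4.1), $w(E_1)\ge\sum_sq_{j_s,1}-(r-1)$.

If $q_{j,k}>0$ for some $k\ge2$, then $b_j>1/2$. Since $\operatorname{mult}_C\Theta<1$, at most one branch has such a coefficient, and its component $S_j$ has multiplicity one along $C$.

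In that case choose regular parameters $x,y$ with $S_j=(x=0)$. The monomial valuations with weights $(k,1)$, $k\ge2$, have log discrepancy at most $1+k(1-b_j)$. Their weights supply the remaining terms $q_{j,k}$. ∎

### Comparison of two models

By (Ext), each $X_i$ has a crepant $\mathbb Q$-factorial terminal model $(Y_i,\Theta_i+\mathbf M)$. The prime divisors on $Y_i$ are exactly those with $a_i\le1$. So each map $Y_i\dashrightarrow Y_{i+1}$ is a birational contraction. By Lemma 2.2, after discarding finitely many terms, all the $Y_i$ are isomorphic in codimension one.

The coefficients of $\Theta_i$ are nonincreasing. After discarding more terms, we may assume that the components $S_j$, their weights $w_i(S_j)$, and the finitely many nonzero integers $q_{j,k}$ are independent of $i$.

Write $S_{j,i}$ for the copy of $S_j$ on $Y_i$. Fix a neat open set $Y_0^*\subset Y_0$. The following constants do not depend on $i$:

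- $c$, the total $w_0$-weight of the divisors with centre in $Y_0\setminus Y_0^*$;
- $\beta=b_2(Y_0^*\setminus S)$;
- $\beta_j=b_2\big((S_{j,0}^\nu)^{\rm reg}\big)$.

Now fix $i$. Choose an open set $Y^\circ\subset Y_0^*$ that is a neat open subset of both $Y_0$ and $Y_i$. By Lemma 4.1(2), $w_0(E)=w_i(E)$ whenever the centre of $E$ meets $Y^\circ$.

For $h\in\{0,i\}$, let $\Phi_h$ be the total $w_h$-weight of all the other divisors. It is finite by Lemma 4.1(1), and
$$\sum_E\big(w_0(E)-w_i(E)\big)=\Phi_0-\Phi_i.$$
Put $S_j^\circ=S_j\cap Y^\circ$ and $u_j=u(S_j^\circ)$. Let $m_{j,h}$ be the number of prime divisors in $S^\nu_{j,h}\setminus S_j^\circ$.

On $Y_0$, Lemmas 4.1(2) and 3.2 give
$$\Phi_0\le c+\sum_jq_jm_{j,0}\le c+\sum_jq_j(u_j+\beta_j).\tag{4.2}$$

On $Y_i$, let $\gamma$ and $\tau$ be as in Proposition 3.3. The $m_{j,i}$ divisors on $S^\nu_{j,i}$ are exactly its branches along the $\gamma$ subvarieties counted there. Each of the $\tau$ divisors has centre inside $\operatorname{Supp}\Theta_i$, so it has $a_i<2$ and weight at least one. By Lemma 4.2,
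$$\Phi_i\ge\gamma+\sum_j(q_j-1)m_{j,i}+\tau.$$

Removing a closed set of codimension at least two from a smooth variety does not change $H^2$. Hence $b_2(Y^\circ\setminus S)=\beta$, and Proposition 3.3 gives $\gamma+\tau\ge\sum_ju_j-\beta$. Also $m_{j,i}\ge u_j$ by Lemma 3.2, and $q_j\ge1$. Therefore
$$\Phi_i\ge\sum_jq_ju_j-\beta.\tag{4.3}$$

Subtracting (4.3) from (4.2), we obtain
$$\sum_E\big(w_0(E)-w_i(E)\big)\le c+\beta+\sum_jq_j\beta_j.$$
The right side is independent of $i$. The left side is an integer that is nondecreasing in $i$, and it increases whenever $w_{i+1}\ne w_i$. So the $w_i$ are eventually equal. This proves Theorem C. ∎

## 5. Termination in codimension two

**Lemma 5.1.** *Let $(X,\sum b_jB_j+\sum\mu_l\mathbf M_l)$ be an NQC klt pair. Let $\Lambda$ be the finite set of nonnegative integral combinations of the $b_j$ and $\mu_l$ that are less than $2$. Then every codimension-two subvariety $C\subset X$ is the centre of a divisor $E$ with*
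$$a(E)=(2-\ell)/k$$
*for some $\ell\in\Lambda$ and some integer $k\ge1$.*

*Proof.* A small $\mathbb Q$-factorialization is an isomorphism over the generic point of $C$. So $X$ is $\mathbb Q$-factorial and klt near that point, and has quotient singularities there [GKKP, Proposition 9.3].

Hence there is a quasi-finite morphism $\widetilde X\to X$, étale in codimension one, from a smooth quasi-projective variety with a subvariety $\widetilde C$ dominating $C$. Pull back the pair to $\widetilde X$, and let $\widetilde E$ be the blow-up of $\widetilde C$.

The trace on $\widetilde X$ of each pulled-back $\mathbf M_l$ is Cartier. By negativity, the pullback of this trace exceeds $\mathbf M_l$ along $\widetilde E$ by a nonnegative integer. Thus $a(\widetilde E)=2-\ell$, where $\ell$ is a nonnegative integral combination of the $b_j$ and $\mu_l$.

The valuation $\operatorname{ord}_{\widetilde E}$ restricts to $k\cdot\operatorname{ord}_E$ for a divisor $E$ with centre $C$. The Hurwitz formula gives $a(\widetilde E)=k\,a(E)>0$, as in [KM, Proposition 5.20]. ∎

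The next theorem contains Theorem B, which is the case $R_i=\emptyset$ for an MMP.

**Theorem 5.2.** *Let $(X_i,B_i+\mathbf M)$ be a chain of NQC sub-pairs of dimension $n$, and let $(R_i)$ be untouched. Suppose that on $X_i\setminus R_i$ the sub-pair is klt, and that $B_i$ is effective there with coefficients in a fixed DCC set.*

*Then $L_i$ and $L_i^+$ have codimension at least three for $i\gg0$. If $n\le4$, then $G_i=0$ for $i\gg0$.*

*Proof.* *Step 1: reduction to $R_i=\emptyset$.* Take a log resolution $W\to X_0$ on which $\mathbf M$ descends. Let $\Delta$ be the positive part of the crepant boundary, with the components that map into $R_0$ deleted. Then $(W,\Delta+\mathbf M)$ is klt.

The divisor $\mathbf M_W$ is nef and big over $X_0$, so it can be absorbed into an ordinary klt boundary. By [BCHM, Theorem 1.2], the pair has an ample model $g:\widehat X_0\to X_0$. This model is a klt pair, and it coincides with the original pair over $X_0\setminus R_0$. If $\widehat D_0$ is its log canonical divisor, then $\widehat D_0-g^*D_0$ is $g$-ample and supported over $R_0$.

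Near the image of $R_0$, each $X_i$ and each $V_i$ is isomorphic to $X_0$. Glue $g$ into each of them. The results are projective, because the relatively ample divisor just found extends by zero. We get a chain of klt pairs with coefficients in a DCC set and with the same loci $L_i$ and $L_i^+$. So we may assume $R_i=\emptyset$.

*Step 2: codimension one.* A prime divisor $E\subset L_i^+$ satisfies
$$a_0(E)\le a_i(E)<a_{i+1}(E)=1-\operatorname{coeff}_EB_{i+1}\le1.$$
So $E$ belongs to the finite set $\{a_0<1\}$. By the DCC, each such $E$ occurs for only finitely many $i$. Thus $L_i^+$ eventually has codimension at least two. By Lemma 2.2 with $k=n-1$, so does $L_i$.

After discarding finitely many terms, all steps are small. The coefficients of the $B_i$ are then constant, by Lemma 2.1(2).

*Step 3: codimension two.* Let $\varepsilon=\inf a_0>0$. The set
$$\mathcal A=\{(2-\ell)/k:\ \ell\in\Lambda,\ k\ge1\}\cap[\varepsilon,2]$$
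is finite. Suppose $L_i^+$ contains a codimension-two subvariety. Lemmas 5.1 and 2.1 give a divisor $E$ and a number $\alpha\in\mathcal A$ with
$$a_i(E)<\alpha=a_{i+1}(E).$$
By Theorem C, this happens for only finitely many $i$. So $L_i^+$ eventually has codimension at least three. By Lemma 2.2 with $k=n-2$, so does $L_i$.

If $G_i\ne0$ for such an $i$, then Lemma 2.1(4) gives $2(n-3)\ge n-1$, that is, $n\ge5$. ∎

## 6. Log canonical centres of dimension at most four

The next theorem contains Theorem D.

**Theorem 6.1.** *Let $(X_i,B_i+\mathbf M)$ be a chain of NQC pairs with coefficients in a fixed DCC set. Let $(R_i)$ be untouched, and suppose each pair is lc on $U_i=X_i\setminus R_i$. Then, for $i\gg0$, the locus $L_i$ is disjoint from every lc centre of dimension at most four that meets $U_i$.*

*Proof.* In this proof, "lc centre" means the closure of an lc centre of $U_i$. There are finitely many on each $X_i$.

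By Lemma 2.1, the lc centres of $X_{i+1}$ are the transforms of those lc centres of $X_i$ that are not contained in $L_i$. After discarding finitely many terms, no lc centre is contained in any $L_i$.

Fix an lc centre $Z_0$ of dimension at most four, with transforms $Z_i$. We show that $L_i\cap Z_i=\emptyset$ for $i\gg0$, by induction on $\dim Z_0$. The case of dimension zero is clear.

Let $Q_i\subsetneq Z_i$ be the union of $Z_i\cap R_i$ and the lc centres properly contained in $Z_i$. By induction, we may assume that $Q_i\cap L_i=\emptyset$ for all $i$.

*Step 1: a chain on a finite cover of the centre.* Choose a divisor $E$ with centre $Z_0$ and $a_0(E)=0$. Then $a_i(E)=0$ for all $i$.

Let $\Bbbk$ be the algebraic closure of $\mathbb C(Z_0)$ in $\mathbb C(E)$. Let $Z'_i$ be the normalization of $Z_i$ in $\Bbbk$. Let $V_i'$ be the normalization in $\Bbbk$ of the image of $Z_i$ in $V_i$. We get birational morphisms
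$$Z_i'\to V_i'\leftarrow Z'_{i+1}.$$

Add one fixed $\mathbb R$-principal divisor to $\mathbf M$, so that $D_0$ is zero near the generic point of $Z_0$. Then every $D_i$ is zero near the generic point of $Z_i$. So $D_i$ pulls back to an actual $\mathbb R$-Cartier divisor $D_i'$ on $Z_i'$. Both $-D_i'$ and $D'_{i+1}$ are ample over $V_i'$.

Realize $E$ on a sufficiently high log resolution $W$, and let $B_{W,i}$ be the crepant boundary of the $i$-th pair. Put $B_{E,i}=(B_{W,i}-E)|_E$. The induced morphism $g_i:E\to Z'_i$ is a contraction, and
$$K_E+B_{E,i}+\mathbf M|_E\sim_{\mathbb R}g_i^*D_i',$$
$$B_{E,i}-B_{E,i+1}=G_i|_E=g_i^*D_i'-g_{i+1}^*D'_{i+1}.\tag{6.1}$$
In particular, $G_i':=\overline{D_i'}-\overline{D'_{i+1}}$ is effective.

For a prime divisor $P$ over $Z'_i$, let $t_i(P)$ be the threshold in (CBF) for the sub-pair $(E,B_{E,i}+\mathbf M|_E)$. By (6.1),
$$t_{i+1}(P)-t_i(P)=\operatorname{coeff}_PG_i'.$$
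Hence the b-divisor
$$\mathbf M'=\overline{D_i'}-\mathbf K-\sum_P(1-t_i(P))P$$
does not depend on $i$.

By (Ext), $E$ appears on a crepant model of $U_i$ with effective boundary. Let $T_i$ be its normalization on that model. By (Adj), $T_i$ carries an NQC lc pair whose coefficients lie in a DCC set independent of $i$. Over $U_i$, this pair is crepant to $(E,B_{E,i}+\mathbf M|_E)$.

Apply (CBF) to a normal projective compactification of $T_0$ over $Z_0'$, with its crepant sub-pair structure. It shows that $\mathbf M'$ is NQC.

We therefore have a chain of NQC sub-pairs $(Z_i',B_i'+\mathbf M')$. Its log canonical divisors are the $D_i'$, and its log discrepancies are the numbers $t_i(P)$.

*Step 2: the hypotheses of Theorem 5.2.* Let $R_i'\subset Z_i'$ be the preimage of $Q_i$. The locus modified by the $i$-th step of the new chain lies over $L_i$. So $(R_i')$ is untouched.

Over $U_i$, the snc divisor $B_{E,i}$ has coefficients at most one. The image in $X_i$ of each stratum of its coefficient-one part is an lc centre contained in $Z_i$. If the stratum does not dominate $Z_i$, this centre lies in $Q_i$.

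It follows that $t_i(P)>0$ for every $P$ whose centre on $Z_i'$ is not contained in $R'_i$. So the new sub-pairs are klt outside $R_i'$.

Now let $P\not\subset R_i'$ be a prime divisor on $Z_i'$. Over a small neighbourhood of the generic point of $P$, the number $t_i(P)$ is the lc threshold of a nonzero effective Cartier divisor with respect to the pair on $T_i$. That pair has effective boundary, so $t_i(P)\le1$. By (ACC), the numbers $t_i(P)$ lie in a fixed ACC set.

Thus, outside $R_i'$, the divisor $B_i'$ is effective with coefficients in a fixed DCC set.

*Step 3: conclusion.* Since $\dim Z_i'\le4$, Theorem 5.2 gives $G_i'=0$ for $i\gg0$. Then $G_i|_E=0$ by (6.1).

The support of $G_i$ is the full preimage of $L_i$, and it does not contain $E$. If $L_i$ met $Z_i$, this support would meet $E$, and $G_i|_E$ would be nonzero. So $L_i\cap Z_i=\emptyset$ for $i\gg0$. ∎

## 7. Proof of Theorem A

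We first prove two termination statements for generalized pairs.

**Theorem 7.1.** *Every MMP for a projective NQC lc pair of dimension at most four terminates.*

*Proof.* Suppose the MMP is infinite. By Theorem 6.1, after finitely many steps the non-klt loci form an untouched sequence. Theorem 5.2 then gives $G_i=0$ for $i\gg0$, a contradiction. ∎

Now let $(X,B+\mathbf M)$ be a projective NQC lc pair of any dimension. Suppose that
$$D=F+\mathbf P_X,\qquad F\ge0,\quad\mathbf P\text{ NQC}.\tag{7.1}$$
Along an MMP we have $D_i=F_i+\mathbf P_{X_i}$, where $F_i$ is the pushforward of $F$. Put
$$\nu_i(E)=\operatorname{coeff}_E(\overline{D_i}-\mathbf P).$$
By the negativity lemma, $\overline{D_i}-\mathbf P$ is effective, and on a high resolution its support is a union of fibres over $X_i$. Moreover,
$$\nu_i(E)-\nu_{i+1}(E)=a_{i+1}(E)-a_i(E).\tag{7.2}$$

**Theorem 7.2.** *In this situation, suppose that for every $i$, every divisor $E$ with $\nu_i(E)>0$ has centre of dimension at most four on $X_i$. Then the MMP terminates.*

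*In particular, every MMP terminates if $\dim X=5$ and (7.1) holds, or if $\dim X=6$ and (7.1) holds with $F=0$.*

*Proof.* Suppose the MMP is infinite. For $t\ge0$, consider the *$t$-pairs*
$$\big(X_i,\ (B_i+tF_i)+(\mathbf M+t\mathbf P)\big).$$
Their log canonical divisors are $(1+t)D_i$, so they form a chain of NQC pairs with the same loci $L_i$. Their log discrepancies are $a_i-t\nu_i$.

Let $(R_i)$ be an untouched sequence, defined for large $i$. We start with $R_i=\emptyset$. Let $\theta_i$ be the supremum of those $t$ for which the $t$-pair is lc on $U_i=X_i\setminus R_i$.

By (7.2), every divisor with centre in $L_i\subset U_i$ has $\nu_i>0$. So $\theta_i$ is finite. By Lemma 2.1, the $\theta_i$ are nondecreasing. By (ACC), they lie in an ACC set $\mathcal T$ that does not depend on $(R_i)$. So $\theta_i$ equals a constant $\theta\in\mathcal T$ for $i\gg0$.

Apply Theorem 6.1 to the $\theta$-pairs. For large $i$, enlarge $R_i$ by adding all their lc centres of dimension at most four that meet $U_i$. This gives a new untouched sequence. Let $\theta'\in\mathcal T$ be its eventual threshold, so that $\theta'\ge\theta$.

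The threshold $\theta'$ is computed on a log resolution by a divisor $E$ with $\nu_i(E)>0$ whose centre meets the new open set. This centre has dimension at most four, by hypothesis. If $\theta'=\theta$, it would be one of the lc centres just removed. Hence $\theta'>\theta$.

Repeating the construction gives an infinite strictly increasing sequence in $\mathcal T$, a contradiction.

For the last assertion, all centres on a fivefold have dimension at most four. If $F=0$, every divisor with $\nu_i(E)>0$ is exceptional over $X_i$, so on a sixfold its centre has dimension at most four. ∎

*Proof of Theorem A.* Part (1) is a case of Theorem 7.1.

In the other cases we may assume that $D=K_X+B$ is pseudo-effective. For (4), note that otherwise $\mathbf B_-(K_X)=X$, so $n\le4$.

By (MM), there is a log minimal model $(X',B')$. Put $\mathbf P=\overline{K_{X'}+B'}$. This b-divisor is NQC by [Bi11, Proposition 3.2].

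On a common resolution, $\overline D-\mathbf P$ is effective and exceptional over $X'$. So (7.1) holds. By [Na, III.5.14], we also have $\nu_0(E)=\sigma_E(D)$ for every $E$. In particular, $F=0$ when $D$ is movable. Parts (2) and (3) now follow from Theorem 7.2.

For (4), we may assume that $K_X$ is not nef. The locus of a $K_X$-negative extremal ray lies in $\mathbf B_-(K_X)$. It has dimension at least $n/2$, by the Ionescu–Wiśniewski inequality [Wi]. So $n\le8$.

If $\nu_i(E)>0$, then $\sigma_E(K_X)>0$ by (7.2). So the centre of $E$ on $X$ lies in $\mathbf B_-(K_X)$. As $X$ is smooth,
$$a_i(E)\ge a_0(E)\ge n-4.\tag{7.3}$$

Suppose that such a divisor has a centre $C\subset X_i$ of dimension at least five. Then $C$ has codimension $c\le n-5\le3$. The variety $X_i$ is terminal. Minimal log discrepancies are bounded by the dimension in dimension at most three [Am]. Applying this to general hyperplane sections gives a divisor $E'$ with centre $C$ and
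$$a_i(E')\le c\le n-5.$$

The support of $\overline{D_i}-\mathbf P$ is a union of fibres over $X_i$, so $\nu_i(E')>0$. This contradicts (7.3). Hence the hypothesis of Theorem 7.2 holds, and the MMP terminates. ∎

**Remark.** Theorems 6.1 and 5.2, together with Lemma 2.1(4), also identify what remains in dimension five. An infinite MMP for an lc fivefold would eventually consist of small steps inside the klt locus, with flipping and flipped loci both of dimension exactly two.
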